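# Sharp rates for multivariate scale mixtures of uniform densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pavlides and Wellner proved that the maximum likelihood estimator (MLE) of a $d$-variate scale mixture of uniforms is Hellinger consistent. They conjectured that, for bounded and compactly supported densities, its squared Hellinger error is $n^{-2/3}$ up to logarithms. We show that the conjecture is true for $d=2$ and false for every $d\ge3$. The minimax rate is exactly $n^{-2/3}(\log n)^{4/3}$ for $d=2$ and $n^{-d/(2d-1)}$ for $d\ge3$, and the MLE attains it. We also find the exact rate for densities bounded away from zero, and the sharp form of the pointwise lower bound of Pavlides and Wellner.

## 1. Introduction

Throughout, $d\ge2$, and inequalities between vectors are coordinatewise. For a measure $\mu$ on $(0,\infty)^d$ put
$$f_\mu(x)=\mu\{\theta:\theta\ge x\}.$$
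The *scale mixtures of uniforms* (SMU densities) are the probability densities of this form. The mixing distribution is $\theta_1\cdots\theta_d\,d\mu(\theta)$.

Let $X_1,\dots,X_n$ be i.i.d. with SMU density $f_0$, and let $\hat f_n$ be the MLE over **all** SMU densities. Put $h^2(f,g)=\int(\sqrt f-\sqrt g)^2$ and $I=(0,1]^d$. Let $\mathcal F(B)$ be the set of SMU densities that vanish outside $I$ and are bounded by $B$. Other compact supports reduce to this case by scaling.

### Previous results

Pavlides and Wellner [PW] proved that $\hat f_n$ exists, is almost surely unique, and is Hellinger consistent. They also proved a local minimax lower bound of order $n^{-1/3}$ for estimating $f_0(x_0)$. Their Conjecture 2, repeated in [GW13, §5.3], states that for every $f_0\in\mathcal F(B)$,
$$h^2(\hat f_n,f_0)=O_P\big(n^{-2/3}(\log n)^{\gamma_d}\big).$$

The best results known to me are those of Kim, Kur and Guntuboyina [KKG]. They proved $Eh^2(\hat f_n,f_0)\lesssim n^{-2/3}(\log n)^{4d-2}$ under an extra hypothesis, such as $\inf_I f_0>0$ or $1/f_0\in L_q(I)$ with $q>1$. They also proved a minimax lower bound of order $n^{-2/3}(\log n)^{(d-1)/3}$. They left the conjecture itself open.

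### New results

Put
$$r_2(n)=n^{-2/3}(\log n)^{4/3},\qquad r_d(n)=n^{-d/(2d-1)}\quad(d\ge3).$$

**Theorem 1.** Let $B>1$.

(a) As $n\to\infty$,
$$\inf_{\tilde f_n}\sup_{f_0\in\mathcal F(B)}Eh^2(\tilde f_n,f_0)\ \asymp\ \sup_{f_0\in\mathcal F(B)}Eh^2(\hat f_n,f_0)\ \asymp\ r_d(n).$$

(b) Let $d\ge3$. For every sequence of estimators $\tilde f_n$ and every positive sequence $\varepsilon_n\to0$, there are a fixed $f_0\in\mathcal F(B)$ and a deterministic subsequence along which
$$h^2(\tilde f_n,f_0)/(\varepsilon_nr_d(n))\to\infty\quad\text{almost surely.}$$

Part (a) proves the conjecture for $d=2$. Since $d/(2d-1)<2/3$ for $d\ge3$, part (b) disproves it in those dimensions, for the MLE and for every other estimator.

**Theorem 2.** Let $B,T>1$ and $0<b<1$. Over each of the classes
$$\{f\in\mathcal F(B): f\ge b\text{ on }I\},\qquad \Big\{f\in\mathcal F(B):\int_I1/f\le T\Big\},$$
the minimax risk in $h^2$ and the maximal risk of $\hat f_n$ are both of order $n^{-2/3}(\log n)^{(2d-1)/3}$.

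This closes the gap between the exponents $(d-1)/3$ and $4d-2$ of [KKG]. The lower bound in Theorem 2 uses the recent entropy theorem of Bilyk, Neumayer and Ullrich [BNU]. Nothing else here depends on that theorem.

**Theorem 3.** Fix $x_0\in(0,\infty)^d$ and put $s_n=n^{-1/3}(\log n)^{2(d-1)/3}$.

(a) Let $f_0=f_{\mu_0}$ be an SMU density, where $\mu_0$ dominates a positive multiple of Lebesgue measure near $x_0$. (This follows from Assumption 4.1 of [PW].) Then there are SMU densities $f_n$ with $h^2(f_n,f_0)\le1/n$ and
$$\inf_{T_n}\max_{f\in\{f_0,f_n\}}E_f|T_n-f(x_0)|\gtrsim s_n.$$
The differences $f_n-f_0$ are smooth, and their derivatives $\partial^S=\prod_{i\in S}\partial_i$, $S\subseteq\{1,\dots,d\}$, are bounded uniformly in $n$.

(b) Consider the SMU densities for which all $\partial^Sf$ are continuous and bounded by a fixed constant on a fixed neighbourhood of $x_0$. Some estimator satisfies $E_f|T_n-f(x_0)|\lesssim s_n$ uniformly over them.

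Since $2(d-1)>d-\frac12$, neither pointwise rate in Conjectures 3a and 3b of [PW] can hold locally uniformly. I do not determine the pointwise behaviour of the MLE itself.

The slow rates in Theorem 1 come from densities that vanish beyond an oblique hypersurface. The matching upper bounds rest on two new entropy estimates, Propositions 6 and 9.

## 2. Notation and standard tools

Constants $c,C$, and those implied by $\lesssim$ and $\asymp$, depend only on $d$ and the fixed data of the theorem in question. The sample size is large. We write $|k|=\sum k_i$ for multi-indices and $|E|$ for volume. Put
$$\mathcal A=\{f_\mu|_I:\ \mu\text{ a measure on }I\text{ of mass}\le1\},\qquad \Theta(x)=x\log^{d-1/2}(e+x).$$
Note that $\Theta(tx)\le t\Theta(x)$ for $t\le1$, and $\Theta(tx)\lesssim t^{3/2}\Theta(x)$ for $t\ge1$.

The entropy $H(u)$ of a class is the logarithm of the least number of sets of diameter at most $u$ that cover it. The bracketing entropy $H_{[\,]}(u)$ is defined in the same way, with brackets of size at most $u$.

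**Grids.** A set $U$ is *upper* if $x\in U$ and $y\ge x$ imply $y\in U$. Complements of upper sets are *lower*. On an upper set $U$ we have $f_\mu=f_{\mu|U}$.

For $x\in[m]^d=\{1,\dots,m\}^d$ let $Q_x=\prod_i((x_i-1)/m,x_i/m]$. We identify sets of indices with unions of cubes. Three facts are used repeatedly.

* **(G1)** The grid $[m]^d$ has at most $4^{m^{d-1}}$ upper sets, since each two-dimensional slice is bounded by one of $\binom{2m}m$ lattice paths.
* **(G2)** The grid splits into at most $dm^{d-1}$ *diagonals* $\{x+j\mathbf 1\}_j$. If $U\subseteq I$ is upper, each diagonal has at most one cube meeting both $U$ and $U^c$. These cubes have total volume at most $d/m$.
* **(G3)** Let $F(x)=\mu(\bigcup_{y\ge x}Q_y)$, with $F=0$ off the grid. Then $F(x)=\sup_{Q_x}f_\mu$, and $f_\mu\ge F(x+\mathbf 1)$ on $Q_x$.

**Probability.** We use Dudley's bound, Sudakov's minoration and the contraction principle [LT]. We also use the Varshamov–Gilbert, Fano and Le Cam bounds [Ts]. Expectations of suprema are outer expectations where necessary. For i.i.d. $Z_i$ we need the following inequalities [vdV, Lemmas 19.33 and 19.36].

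* **(M1)** For $M$ functions with $|\phi|\le b$ and $nE\phi^2\le v$,
$$E\max_\phi\Big|\sum_i(\phi(Z_i)-E\phi)\Big|\lesssim\sqrt{v\log 2M}+b\log 2M.$$
In particular, if $0\le\phi\le b$ and $nE\phi\le w$, then $E\max_\phi\sum_i\phi(Z_i)\lesssim w+b\log 2M$.
* **(M2)** Use the norm $(nE\phi^2)^{1/2}$. For a class with $|\phi|\le2$ and norms at most $\gamma$, put $\mathcal J=\int_0^\gamma\sqrt{1+H_{[\,]}(u)}\,du$. Then
$$E\sup_\phi\Big|\sum_i(\phi(Z_i)-E\phi)\Big|\lesssim \mathcal J+\mathcal J^2/\gamma^2.$$

## 3. Hellinger entropy for $d\ge3$

In this section $d\ge3$ and $\beta=1/(16(d-1))$.

**Lemma 4.** Let $M$ be a power of two and $A,\eta>0$. Consider the functions $F\wedge1$ on $[M]^d$, where $F(x)=\mu\{y\ge x\}$ and $\mu$ is a measure on $[M]^d$ of mass at most $A$. In the supremum norm,
$$H(\eta)\lesssim\eta^{-1}A^{1-\beta}M^{(d-1)\beta}.$$

*Proof.* A dyadic box has *shape* $k$ if its side lengths are $2^{k_1},\dots,2^{k_d}$. Each interval $\{x_i,\dots,M\}$ is a disjoint union of dyadic intervals of distinct lengths. Taking products gives a partition $\mathcal D(x)$ of $\{y\ge x\}$ with at most one box of each shape.

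For a dyadic box $R$ with lower corner $r$, put $O_R=\{y\ge r\}$ and
$$c_R=\min\{\mu(R),\,(1-\mu(O_R\setminus R))_+\}.$$
These coefficients have two properties.

(i) $F(x)\wedge1=\big(\sum_{R\in\mathcal D(x)}c_R\big)\wedge1$.

This is clear if $c_R=\mu(R)$ throughout $\mathcal D(x)$. Otherwise, among the $R\in\mathcal D(x)$ with $c_R<\mu(R)$, choose one whose lower corner is maximal. Then $O_R\setminus R$ is a union of boxes $R'\in\mathcal D(x)$ with $c_{R'}=\mu(R')$. Hence
$$F(x)\ge\sum_{R'\in\mathcal D(x)}c_{R'}\ge c_R+\mu(O_R\setminus R)\ge1.$$

(ii) If distinct boxes of one shape have lower corners forming a chain, their coefficients sum to at most $1$.

Indeed, let $R$ be the first of them with $c_R>0$. The later ones are disjoint subsets of $O_R\setminus R$, and $c_R\le1-\mu(O_R\setminus R)$.

Put $S=M^{d-1}$. Arrange the boxes of shape $k$ in columns parallel to their shortest side. There are at most $S2^{-|k|/2}$ columns, so by (ii),
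$$\sum_{R\text{ of shape }k}c_R\le a_k:=\min\{A,\,S2^{-|k|/2}\}.$$

Choose $\gamma_k=c\eta2^{-\beta|k|/8}$ with $\sum_k\gamma_k\le\eta$, and record $q_R=\lfloor c_R/\gamma_k\rfloor$ for every box $R$ of every shape $k$. By (i), functions with the same record differ by at most $\eta$. It remains to count records.

Fix $k$, and mark the lower corners of the boxes with $q_R\ge1$. Divide the grid into $2^{id}$ equal cubes, where $0\le i\le\log_2M$, and let $t_i$ be the number of these cubes containing a mark. Marks in different cubes of one diagonal form a chain. By (ii) and (G2),
$$t_i\le\gamma_k^{-1}\min\{a_k,\,d2^{i(d-1)}\}\le\gamma_k^{-1}A^{1-\beta}(S2^{-|k|/2})^{\beta/2}(d2^{i(d-1)})^{\beta/2}.$$
Both $\sum_it_i$ and $\sum_Rq_R\le a_k/\gamma_k$ are therefore at most
$$T_k:=C\eta^{-1}A^{1-\beta}S^\beta2^{-\beta|k|/8}.$$

The cubes containing marks form a rooted subtree, possibly empty, of the $2^d$-ary tree. It has at most $T_k$ vertices. Listing the children of each vertex shows that there are at most $e^{CT_k}$ such subtrees. Given the marks, there are at most $2^{T_k}$ choices for the positive integers $q_R$. Summing $T_k$ over $k$ finishes the proof. ∎

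**Lemma 5.** Let $m=2^J$ and $K\ge1$ be powers of two. The functions $f_\mu\wedge1$ on $I$, with $\mu$ of mass at most $m^{d-1}$, are covered by $\exp(Cm^{d-1}K^{9/8})$ brackets of $L_2$-size $Cm^{-1/2}K^{-1}$. For $K=1$ the restriction on the mass can be dropped.

*Proof.* Let $f=f_\mu$. For $0\le j\le J$, let $U_j$ and $V_j$ be the unions of the dyadic cubes of side $2^{-j}$ contained in $\{f\le1\}$ and in $\{f>1\}$ respectively. Record these sets. By (G1) there are at most $\exp(Cm^{d-1})$ possibilities.

With $U_{-1}=\emptyset$, define
$$E_j=U_j\setminus U_{j-1},\quad\mu_j=\mu|U_j\quad(j<J),\qquad E_J=I\setminus(U_{J-1}\cup V_J),\quad\mu_J=\mu.$$
The sets $E_0,\dots,E_J,V_J$ partition $I$, and $f=f_{\mu_j}$ on $E_j$. For $j\ge1$ the set $E_j$ misses $U_{j-1}\cup V_{j-1}$. So (G2) gives $|E_j|\le2d\,2^{-j}$, which also holds for $j=0$.

The part of any column of cubes lying in $U_j$ has $\mu$-mass at most $1$, by (G3) applied to its first cube. Hence every $\mu_j$ has mass at most $2^{j(d-1)}$.

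Apply Lemma 4 to $\mu_j$ on the grid with $M=mK^2$, at accuracy $\eta_j=2^{j-J}/K$, and record the resulting class. The logarithm of the number of possibilities is
$$\lesssim\sum_{j\le J}K2^{J-j}\,2^{j(d-1)}(M/2^j)^{1/16}=m^{d-1}K^{9/8}\sum_{j\le J}2^{-(J-j)(d-2-1/16)}\lesssim m^{d-1}K^{9/8}.$$
If $K=1$, then $\eta_J=1$. Nothing need then be recorded about $\mu_J$, so its mass is irrelevant.

Let $e=\sum_j\eta_j1_{E_j}$, so that $\|e\|_2^2\lesssim1/(mK^2)$. For each record choose a representative, and let $\phi=F\wedge1$ be its function on the $M$-grid. By (G3), every $f\wedge1$ with this record satisfies
$$\phi(x+\mathbf 1)-e(x+\mathbf 1)\le f\wedge1\le\phi(x)+e(x)\quad\text{on }Q_x,$$
where both functions are zero off the grid. Telescoping along diagonals gives $\|\phi-\phi(\cdot+\mathbf 1)\|_2^2\le d/M$. The bracket thus has the required size. ∎

**Proposition 6.** For $d\ge3$, the class $\{\sqrt f:f\in\mathcal A\}$ satisfies $H_{[\,]}(\varepsilon)\lesssim\varepsilon^{-2(d-1)/d}$ in $L_2(I)$.

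*Proof.* Fix $J\ge1$. Put $\lambda_j=2^{-j(d-1)}$ and $\psi(y)=(\sqrt{y_+}-2^{-(d-1)/2})_+$. The function $\psi$ is nondecreasing and Lipschitz, and
$$\sqrt f=\sqrt{f\wedge\lambda_{2J}}+\sum_{j=0}^{2J-1}\sqrt{\lambda_j}\;\psi\big((f/\lambda_j)\wedge1\big).$$
The first term lies between $0$ and $2^{-Jd/2}$. We bracket the $j$th summand by Lemma 5.

For $j\le J$, take $m=2^j$ and $K\asymp2^{(J-j)(d/2+1/4)}$. The brackets have size $\lesssim2^{-Jd/2}2^{-(J-j)/4}$. The logarithm of their number is $\lesssim2^{J(d-1)}2^{-(J-j)(14d-41)/32}$.

For $j>J$, take $m=2^{2J-j}$ and $K=1$. The size is $\lesssim2^{-Jd/2}2^{-(j-J)(d-2)/2}$, and the logarithm of the number is $\lesssim2^{(2J-j)(d-1)}$.

All four series converge geometrically because $d\ge3$. Adding the brackets gives $H_{[\,]}(C2^{-Jd/2})\lesssim2^{J(d-1)}$. ∎

## 4. Weighted $L_2$ entropy and the case $d=2$

For Lebesgue measure the next bound is due to Blei, Gao and Li [BGL]. We need it for arbitrary weights. The proof adapts the splitting into low and high frequencies used for the Brownian sheet [DKLL], by means of the range trees of computational geometry.

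**Lemma 7.** Let $\omega$ be a finitely supported or absolutely continuous measure on $I$ of mass $S^2$. In $L_2(\omega)$, the class $\mathcal A$ has entropy $H(u)\lesssim\Theta(S/u)$.

*Proof.* Assume $S=1$. If $\omega$ is finitely supported, round $\mu$ down to the grid generated by the support and $0$, discarding mass that acquires a zero coordinate. This preserves $f_\mu$ on the support and makes it constant on the half-open cells. We can then spread each atom of $\omega$ over the cell of which it is the upper corner. So we may assume that $\omega$ is absolutely continuous.

*Claim.* For an absolutely continuous measure of mass at most $2^\ell\tau$, there is a linear space $V$ of dimension at most $2^\ell(\ell+1)^{d-1}$ with the following property. Every orthant $O=(0,\theta]$ contains a set $O'$ with $1_{O'}\in V$ such that $O\setminus O'$ has mass at most $(\ell+2)^{d-1}\tau$.

In dimension one, use $2^\ell$ intervals of equal mass. For the inductive step, cut along the first coordinate into $2^j$ slabs of equal mass, in a nested way, for $j=0,\dots,\ell$. The set $\{x_1\le\theta_1\}$ is a disjoint union of at most one slab for each $j$ and a remainder of mass at most $\tau$. In each slab apply the induction hypothesis, with $\ell-j$, to the other coordinates. The total dimension is at most $\sum_j2^j2^{\ell-j}(\ell+1)^{d-2}$. The omitted mass is at most $\tau+(\ell+1)(\ell+2)^{d-2}\tau$. This proves the claim.

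Take $\tau=2^{-\ell}$, and let $\Pi$ be the orthogonal projection onto $V^\perp$. Then $\|\Pi1_O\|^2\le2^{-\ell}(\ell+2)^{d-1}$. Using marginal quantiles, the functions $1_O$ have covering numbers at most $(C/u)^{2d}$ for $u\le1$. By Dudley's bound, $\{\Pi1_O\}\cup\{0\}$ has Gaussian width $\lesssim2^{-\ell/2}(\ell+2)^{d/2}$. The same holds for its closed convex hull, which contains $\Pi\mathcal A$.

Apply Sudakov's minoration in $V^\perp$ and the volume bound in $V$. Any subset of $\mathcal A$ of diameter $2u$ splits into sets of diameter $u$, the logarithm of whose number is
$$\lesssim2^\ell(\ell+1)^{d-1}+u^{-2}2^{-\ell}(\ell+2)^d.$$
For $u<1$ choose $2^\ell\asymp u^{-1}\log^{1/2}(e/u)$. The bound becomes $C\Theta(1/u)$. Summing over dyadic scales proves the lemma. ∎

For the rest of this section let $d=2$, $m\ge2$, $\delta=1/m$ and $L=\log(1+m)$. The next lemma controls the integral of $1/f_\mu$ outside an upper set of small $\mu$-mass.

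**Lemma 8.** Let $f_\mu\in\mathcal A$, let $F$ be as in (G3), and give $x\in[m]^2$ the weight $\nu_x=\delta^2/(F(x)+\delta)$. For every $r>0$ there is an upper set $U\subseteq[m]^2$ with
$$\mu(U)\le r,\qquad\nu(U^c)\le2L/r.$$

*Proof.* Put $\alpha=r^2/(2L)$. Form a network with a left and a right copy of the grid. Join the source to left $x$ with capacity $\alpha\nu_x$. Join left $x$ to right $y$ with infinite capacity when $x\le y$. Join right $y$ to the sink with capacity $\mu(Q_y)$.

Given a finite cut, let $U$ be the upper set generated by the left vertices on the source side. The capacity of the cut is at least $\mu(U)+\alpha\nu(U^c)$. By the max-flow min-cut theorem, it suffices to show that every flow has value at most $r$.

Let $\phi_x$ be the flow through left $x$, and put $\Phi(x)=\sum_{y\ge x}\phi_y$. Then $\Phi\le F\le1$, so $\phi_x\le\alpha\delta^2/(\Phi(x)+\delta)$. Put
$$a_{ij}=\sum_{j'\ge j}\phi_{ij'}=\Phi(i,j)-\Phi(i+1,j).$$
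Since $a_{ij}^2-a_{i,j+1}^2\le2\phi_{ij}a_{ij}$,
$$\sum_ia_{i1}^2\le2\alpha\delta^2\sum_{i,j}\frac{\Phi(i,j)-\Phi(i+1,j)}{\Phi(i,j)+\delta}\le2\alpha\delta^2\sum_{i,j}\log\frac{\Phi(i,j)+\delta}{\Phi(i+1,j)+\delta}\le2\alpha\delta L.$$
By Cauchy–Schwarz, the value $\sum_ia_{i1}$ is at most $\sqrt{2\alpha L}=r$. ∎

**Proposition 9.** Let $\omega$ be finitely supported, with $\omega(Q_x)\le\Omega\delta^2$ for all $x\in[m]^2$. For every $u>0$, the class $\mathcal A$ splits into at most $\exp\{CmL+C\Theta(\sqrt{\Omega L}/u)\}$ parts such that, for $f,f'$ in the same part,
$$\int\frac{(f-f')^2}{f+\delta}\,d\omega\le u^2.$$

*Proof.* Let $f=f_\mu$ and $k_*=\lceil\log_2m\rceil$. Take $U_0=I$ and $U_{k_*}=\emptyset$. For intermediate $k$, take $U_k$ from Lemma 8 with $r=2^{-k}$. The total $\nu$-mass is at most $m$, so for all $0\le k\le k_*$,
$$\mu(U_k)\le2^{-k},\qquad\nu(U_k^c)\le2^{k+1}L.$$

On $Q_x$, let $w$ be the largest number $2^l\delta$, $l\ge0$, not exceeding $F(x+\mathbf 1)+\delta$. Then $w\le f+\delta$, and $w$ is monotone with $O(L)$ values. Record $w$ and all the $U_k$. By (G1) there are at most $e^{CmL}$ records. Fix one.

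The sets $E_k=U_k\setminus U_{k+1}$ cover $I$. Telescoping along diagonals gives
$$\sum_x\Big(\frac{\delta^2}{F(x+\mathbf 1)+\delta}-\nu_x\Big)\le2,$$
and the terms are nonnegative. Hence the measure $\omega_k=1_{E_k}w^{-1}\omega$ has mass at most $2\Omega(\nu(U_{k+1}^c)+2)\lesssim2^k\Omega L$.

On $E_k$, the function $f$ agrees with $f_{\mu|U_k}\in2^{-k}\mathcal A$. Apply Lemma 7 in $L_2(\omega_k)$ at accuracy $u_k=cu2^{-k/4}$, where $\sum u_k^2\le u^2$. The total entropy is
$$\lesssim\sum_k\Theta\big(C2^{-k/4}\sqrt{\Omega L}/u\big)\lesssim\Theta(\sqrt{\Omega L}/u).\qquad∎$$

## 5. Upper bounds for the MLE

We use the offset Rademacher complexity of [LRS]. For a class $\mathcal G$ of functions with values in $[-1,1]$ and independent uniform signs $\sigma_i$, put
$$\mathfrak R(\mathcal G)=E\sup_{g\in\mathcal G}\sum_{i=1}^n\big(\sigma_ig(X_i)-\tfrac14g(X_i)^2\big).$$

**Lemma 10.** Let $s\ge2$.

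(a) Suppose that $\{(g(X_i))_i:g\in\mathcal G\}\subset\mathbb R^n$ has Euclidean entropy $H(u)\lesssim D+\Theta(S/u)$. Here $D$ is a constant, and $S$ is a function of the sample with $ES^2\le s^2$. Then
$$\mathfrak R(\mathcal G)\lesssim D+s^{2/3}(\log s)^{(2d-1)/3}.$$

(b) Suppose that $H_{[\,]}(u)\lesssim(s/u)^p$ in the norm $(nEg^2)^{1/2}$, for a fixed $p\in(0,2)$. Then $\mathfrak R(\mathcal G)\lesssim s^{2p/(2+p)}$.

*Proof.* Assign to each $g$ a representative $\bar g$ at scale $\gamma$. In (b), take the lower end of its bracket, with brackets clipped to $[-1,1]$. Pointwise,
$$\sigma g-\tfrac14g^2\le(\sigma\bar g-\tfrac18\bar g^2)+\sigma(g-\bar g)+\tfrac14(g-\bar g)^2.$$
We have $E_\sigma\exp\{\frac14\sum_i(\sigma_i\bar g(X_i)-\frac18\bar g(X_i)^2)\}\le1$. So the first term contributes at most four times the entropy at scale $\gamma$. At scales $u\le\gamma$, the differences $g-\bar g$ have at most twice the entropy of $\mathcal G$.

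In (a), the third term contributes at most $\gamma^2$. By Dudley's bound, the second contributes $\lesssim\gamma\sqrt{D+\Theta(S/\gamma)}$ given the sample. Therefore
$$\mathfrak R\lesssim\gamma^2+D+E\Theta(S/\gamma)\lesssim\gamma^2+D+\Theta(s/\gamma).$$
Take $\gamma^3=s(\log s)^{d-1/2}$.

In (b), take $\gamma^2=(s/\gamma)^p$. The second term contributes $\lesssim\gamma^2$ by (M2), applied to $Z_i=(\sigma_i,X_i)$. So does the third, by (M1) applied to the squared widths of the brackets. ∎

Write $g_f=(f-f_0)/(f+f_0)$, with $0/0=0$. Where $f_0>0$, it is increasing in $f$, and
$$|g_f-g_{f'}|\le\frac{2|f-f'|}{f+f_0},\qquad|g_f-g_{f'}|\le\frac{2|\sqrt f-\sqrt{f'}|}{\sqrt{f_0}}.\tag{1}$$
The next proposition will be applied to rescaled boxes, so its $f_0$ need not integrate to one.

**Proposition 11.** Let $f_0\in\mathcal A$. Suppose that the law of $X_1$, restricted to $I$, has density $(N/n)f_0$, where $N$ is large. Let $\mathcal G=\{g_f1_I:f\in\mathcal A\}$. Then:

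(a) $\mathfrak R(\mathcal G)\lesssim Nr_d(N)$;

(b) $\mathfrak R(\mathcal G)\lesssim s^{2/3}(\log s)^{(2d-1)/3}$ whenever $s^2\ge N\int_I1/f_0$.

*Proof.* (b) Apply (1), Lemma 7 and Lemma 10(a) with $\omega=\sum_{X_i\in I}f_0(X_i)^{-2}\delta_{X_i}$. Its expected mass is $N\int1/f_0$.

(a) For $d\ge3$, Proposition 6 and (1) give the hypothesis of Lemma 10(b), with $s^2=N$ and $p=2(d-1)/d$. The resulting bound is $N^{(d-1)/(2d-1)}=Nr_d(N)$.

For $d=2$, take $m=\lceil(N/\log^2N)^{1/3}\rceil$ and $\delta=1/m$. We treat separately the observations in $\{f_0>\delta\}$ and those in $\{f_0\le\delta\}$.

*The set $\{f_0>\delta\}$.* Let $\omega$ give weight $1/f_0(X_i)$ to each observation in this set, and let $\Omega=\max_x\omega(Q_x)/\delta^2$. By (M1), $E\Omega\lesssim N+m^3\log m\lesssim N$. By (1), the sum of $(g_f-g_{f'})^2$ over these observations is at most
$$4\int\frac{(f-f')^2}{f+\delta}\,d\omega.$$
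Apply Proposition 9 and Lemma 10(a) with $s^2\asymp N\log N$. The contribution is
$$\lesssim m\log m+(N\log N)^{1/3}\log N\lesssim Nr_2(N).$$

*The set $\{f_0\le\delta\}$.* For $\lambda=\delta,\delta/2,\dots$ consider $E=\{\lambda/2<f_0\le\lambda\}$, and put $v=f/(f+\lambda)$. On $E$,
$$g_f=\frac{v-\rho(1-v)}{v+\rho(1-v)},\qquad\rho=f_0/\lambda\in(\tfrac12,1],$$
which is $4$-Lipschitz in $v\in[0,1]$. Also $v=\int_0^11_{\{v>t\}}dt$ is a mixture of indicators of lower sets. Drop the quadratic term and use contraction. The contribution of $E$ is at most
$$4\,\mathbb E\sup_{D\text{ lower}}\sum_i\sigma_i1_{D\cap E}(X_i).$$

We claim that this is $\lesssim\sqrt z\log(e+z)$, where $z=N\lambda$. For $z\le1$, bound it by the expected number of observations in $E$.

For $z>1$, choose $J$ with $2^J\asymp\sqrt z$. Let $D_j\subseteq D\subseteq D_j^+$ be the inner and outer approximations of $D$ by dyadic squares of side $2^{-j}$. By (G1) and (G2), the sets $D_{j+1}\setminus D_j$ and $D_j^+\setminus D_j$ have area $\lesssim2^{-j}$ and range over at most $e^{C2^j}$ possibilities. By (M1), $D_0$ contributes $\lesssim\sqrt z$, and each increment with $j<J$ contributes $\lesssim\sqrt z+2^j$. The remainder is bounded by the number of observations in $(D_J^+\setminus D_J)\cap E$. The expected maximum of that number is $\lesssim z2^{-J}+2^J$. This proves the claim.

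Summing over $\lambda$ gives $C\sqrt{N\delta}\log N\lesssim Nr_2(N)$. ∎

### Proof of the upper bounds in Theorems 1 and 2

Let $f_0\in\mathcal F(B)$. Let $P$ and $P_n$ be the true and empirical distributions.

*Step 1: bounding the MLE.* By [PW, Theorem 3.1], almost surely $\hat f_n=f_{\hat\mu}$, where $\hat\mu$ is finitely supported in $I$ and
$$P_n\big[1\{X\le\theta\}/\hat f_n(X)\big]=\theta_1\cdots\theta_d\quad\text{at every atom }\theta.$$
For $k\in\mathbb N_0^d$ let $C_k=\prod_i(2^{-k_i-1},2^{-k_i}]$, with upper corner $y_k$. Integrating the identity over $C_k$ against $\hat\mu$ gives
$$2^{-|k|-d}\hat\mu(C_k)\le P_n((0,y_k]).$$

Let $\mathcal K=\{k:2^{|k|}\le n^{3/4}\}$. By Chernoff's bound, outside an event of probability at most $|\mathcal K|e^{-n^{1/4}/3}$, we have $P_n((0,y_k])\le2B2^{-|k|}$ for all $k\in\mathcal K$. Then, on each such $C_k$,
$$\hat f_n\le\sum_{k'\le k}\hat\mu(C_{k'})\le2^{d+1}B\prod_i(k_i+1)\le\Lambda_k:=CB2^{|k|/4}.$$
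Let $\mathcal H$ be the set of SMU densities on $I$ that are at most $\Lambda_k$ on $C_k$ for all $k\in\mathcal K$. It contains $f_0$, and the probability that $\hat f_n\notin\mathcal H$ is $o(1/n)$.

*Step 2: the basic inequality.* We use the usual comparison with the midpoint [vdG]. Let $g=g_{\hat f_n}$ and
$$\Delta=\int\frac{(\hat f_n-f_0)^2}{\hat f_n+f_0}\ge h^2(\hat f_n,f_0).$$
Then $Pg=-\Delta/2$ and $Pg^2\le\Delta$. Since $(\hat f_n+f_0)/2$ is an SMU density,
$$0\le P_n\log(1+g)\le P_n(g-g^2/4).$$
Therefore
$$\Delta/4\le(P_n-P)g-\tfrac14(P_n+P)g^2.$$

The supremum of the right side over $\{g_f:f\in\mathcal H\}$ is nonnegative. To bound its expectation, replace $P$ by an independent empirical distribution, using Jensen's inequality. Then swap paired observations at random, which leaves the quadratic term unchanged. We obtain
$$nEh^2(\hat f_n,f_0)\le8\,\mathfrak R(\{g_f:f\in\mathcal H\})+o(1).\tag{2}$$

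*Step 3: summing over boxes.* The complexity in (2) is at most the sum of the complexities of the restrictions to the boxes $C_k$. The boxes with $k\notin\mathcal K$ contribute at most their expected number of observations. This is $\lesssim n^{1/4}(\log n)^{d-1}$, which is negligible.

For $k\in\mathcal K$, map $C_k$ affinely onto $I$ and divide all functions by $\Lambda_k$. The restriction of each $f_\mu\in\mathcal H$ then belongs to $\mathcal A$. To see this, keep the mass at points strictly above the lower corner of $C_k$, and move it by $\theta\mapsto\theta\wedge y_k$. This preserves $f_\mu$ on $C_k$ and leaves total mass $\sup_{C_k}f_\mu$.

Proposition 11 now applies with
$$N_k=n\Lambda_k|C_k|\asymp n2^{-3|k|/4}\ge n^{7/16}.$$
Since $N_kr_d(N_k)\lesssim2^{-|k|/4}nr_d(n)$, summing over $k$ proves the upper bound in Theorem 1.

For Theorem 2 it suffices to treat $\int_I1/f_0\le T$. Monotonicity gives $\int_{C_k}1/f_0\le2^{-|k|}T$. So Proposition 11(b) applies with $s^2=n\Lambda_k^22^{-|k|}T\asymp n2^{-|k|/2}$. The sum over $k$ is $\lesssim n^{1/3}(\log n)^{(2d-1)/3}$, as required. ∎

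## 6. Lower bounds in Hellinger distance

Fix $a\in(0,1)$ and $\kappa\in(0,1]$ with $a^{-d}+\kappa\le B$. If $\mu$ is carried by $(a,1]^d$ and has mass at most $\kappa$, then
$$p=f_\mu+\Big(1-\int f_\mu\Big)a^{-d}1_{(0,a]^d}\tag{3}$$
belongs to $\mathcal F(B)$ and equals $f_\mu$ on $(a,1]^d$.

Let $w$ take the values $1,-1,-1,1,-1,1,1,-1$ on the successive eighths of $(0,1]$, and vanish elsewhere. It is orthogonal to $1$, $x$ and $x^2$. Hence $W(x)=\int_x^\infty w$ vanishes outside $(0,1)$ and is orthogonal to affine functions.

For a box $R$, let $w_R$ and $W_R$ be the tensor products of $w$ and $W$, rescaled to $R$. Then
$$\int_{\theta\ge x}w_R(\theta)\,d\theta=|R|\,W_R(x),\qquad\int W_R=0,\qquad\|W_R\|_2^2=c_0|R|.\tag{4}$$
The $W_R$ of distinct $8$-adic boxes are orthogonal. Indeed, if one $8$-adic interval strictly contains another, the function of the larger interval is affine on the smaller one.

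### 6.1. Theorem 1 for $d\ge3$

We place mass on an antichain of cubes. Antichains are a standard device for coordinatewise monotone functions [GW07]. Here they make the density very small exactly where it is perturbed.

Fix a cube $E\subseteq(a,1]^d$ and a mass $\kappa'\le\kappa$. Put $m=\lceil(4n)^{1/(2d-1)}\rceil$ and divide $E$ into $m^d$ equal cubes. Keep a largest family whose indices have a common coordinate sum. Its size $D$ satisfies $m^{d-1}/d\le D\le m^{d-1}$. No point of one kept cube dominates a point of another.

Put $\alpha=\kappa'm^{1-d}$. For signs $\tau_Q$, let $\mu$ have density $\alpha|Q|^{-1}(1+\tau_Qw_Q)$ on each kept cube $Q$. By (4), the density (3) has the form
$$p_\tau=p_*+\alpha\sum_Q\tau_QW_Q,$$
with $p_*$ independent of $\tau$.

On $Q$ only the mass in $Q$ contributes, so $p_\tau\le\alpha$ there. Thus $Q$ has probability at most $m^{1-2d}\le1/(4n)$. Moreover, the two possible restrictions $p_\pm$ to $Q$ satisfy
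$$\int_Q(\sqrt{p_+}-\sqrt{p_-})^2\ge\int_Q\frac{(p_+-p_-)^2}{4\alpha}=c_0\alpha|Q|.$$

Choose the signs independently and uniformly. By Chernoff's bound, with probability at least $1-e^{-cD}$ at least $D/2$ kept cubes contain no observation. Given the data, the signs of these cubes remain independent and uniform, because the likelihood does not involve them.

On each such cube, whatever the estimator, at least one of the two signs gives loss at least $c_0\alpha|Q|/4$. Another application of Chernoff's bound yields
$$\Pr\big\{h^2(\tilde f_n,p_\tau)\ge c\kappa'|E|\,r_d(n)\big\}\ge1-2\exp\big(-cn^{(d-1)/(2d-1)}\big).\tag{5}$$
This proves the lower bound in (a).

For (b), put $t_l=(1-a)2^{-l}$ for $l\ge1$. Choose cubes $E_l\subset(a,1]^d$ whose first two sides are $(a+t_l,a+2t_l]$ and $(1-2t_l,1-t_l]$. Points in different $E_l$ are incomparable. Choose increasing $n_l$ with $\varepsilon_{n_l}\le2^{-l}|E_l|/l$.

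In $E_l$, perform the construction above with $n=n_l$ and $\kappa'=\kappa2^{-l}$. Apply (3) to the sum of the resulting measures. The proof of (5) applies unchanged to each $l$.

By Borel–Cantelli, almost surely under the joint law of the signs and the data,
$$h^2(\tilde f_{n_l},p_\tau)\ge c\,l\,\varepsilon_{n_l}r_d(n_l)\quad\text{for all large }l.$$
By Fubini's theorem, this holds almost surely for some fixed $\tau$. ∎

### 6.2. Theorem 1 for $d=2$

*A building block.* We use a Riesz product, as in the two-dimensional small ball inequality [Te].

Fix $\ell$, and assign signs $\tau_R$ to the $(\ell+1)8^\ell$ $8$-adic rectangles in $I$ of area $8^{-\ell}$. Let $\xi_j=\sum\tau_Rw_R$, summed over the rectangles of size $8^{-j}\times8^{-(\ell-j)}$. Then $|\xi_j|=1$ on $I$, so
$$0\le\rho_\tau:=\prod_{j=0}^\ell(1+\xi_j)=1+\sum_j\xi_j+\sum_{i<j}\xi_i\xi_j\prod_{i<k<j}(1+\xi_k).$$

Let $i<j$, and let $R$ be an $8$-adic rectangle of size $8^{-j}\times8^{-(\ell-i)}$. On $R$ we have $\xi_i\xi_j=\pm w_R$, and each $\xi_k$ with $i<k<j$ is constant. So the $(i,j)$ term equals $b_Rw_R$ on $R$, with $|b_R|\le2^{j-i}$. Put $b_R=\tau_R$ when $i=j$.

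Thus $\rho_\tau$ is a probability density on $I$, and
$$u_\tau(x):=\int_{\theta\ge x}(\rho_\tau-1_I)\,d\theta=\sum_Rb_R|R|\,W_R(x).$$
Let $\mathrm{Ham}$ denote Hamming distance. Orthogonality gives
$$\|u_\tau\|_2^2\le c_0\sum_{i\le j}4^{j-i}8^{-2(\ell+j-i)}\lesssim(\ell+1)8^{-2\ell},\qquad\|u_\tau-u_{\tau'}\|_2^2\gtrsim8^{-3\ell}\,\mathrm{Ham}(\tau,\tau').\tag{6}$$

*Many scales.* Fix a large $J$, and put $t(x)=1-x_1-x_2$. For $i=1,\dots,J$ and $s=8^{-i}$, take the $8^i-2$ squares
$$Q=(js,(j+1)s]\times(ks,(k+1)s],\qquad j,k\ge0,\quad j+k=8^i-3.$$
On them $s\le t<3s$, so all the squares are disjoint.

Give each such square mass $s/J$, distributed as a rescaled $\rho_\tau$ with $\ell=2J-i$ and with its own signs. Add unit mass spread uniformly on the segment $\{t=0\}$. Call the result $\mu_\tau$. Let $\mu_*$ be the version with $\rho\equiv1$ in every square. All these measures have mass at most $2$, and the total number of signs is $D\asymp J^28^{2J}$.

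At a point $x$ with $t=t(x)>0$, the segment contributes $t$ to $f_{\mu_\tau}(x)$. The orthant $\{\theta\ge x\}$ meets squares of side $s$ only if $s\le t$, and then it meets at most $t/s+2\le3t/s$ of them. Hence
$$t\le f_{\mu_\tau}(x)\le4t,$$
and the same holds for $\mu_*$. In particular, these functions are of order $s$ on a square of side $s$. There, $f_{\mu_\tau}-f_{\mu_*}$ is $s/J$ times a rescaled $u_\tau$. The difference vanishes outside the squares and has integral zero.

Move the measures to $(a,1]^2$, multiply them by $\kappa/2$, and apply (3). This gives densities $p_\tau,p_*\in\mathcal F(B)$. Put $\zeta=J^{-2}8^{-6J}$. In every square, $s^3J^{-2}8^{-3\ell}=\zeta$. So (6) gives
$$h^2(p_\tau,p_{\tau'})\gtrsim\zeta\,\mathrm{Ham}(\tau,\tau'),\qquad\mathrm{KL}(p_\tau\|p_*)\le\int\frac{(p_\tau-p_*)^2}{p_*}\lesssim\zeta D.$$

Let $J$ be the least integer for which $n\zeta$ is below a small constant. The Varshamov–Gilbert bound gives $e^{cD}$ sign vectors at mutual Hamming distance at least $D/8$. By Fano's inequality, the minimax risk is
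$$\gtrsim\zeta D\asymp n^{-1}J^2(n/J^2)^{1/3}\asymp n^{-2/3}(\log n)^{4/3}.$$
This completes the proof of Theorem 1. ∎

### 6.3. Theorem 2

Theorem 1.2 of [BNU] concerns the integration operator $g\mapsto\int_{[0,\cdot]}g$ from $L_2([0,1]^d)$ to $C([0,1]^d)$. It states that the entropy numbers of this operator satisfy $e_k\asymp k^{-1}(\log k)^{d-1/2}$.

For a compact operator on a Hilbert space, the entropies of the operator and of its adjoint are equivalent up to constants [AMS]. The adjoint here maps the unit ball of signed measures into $\mathcal A-\mathcal A$. Together with Lemma 7, this shows that $\mathcal A$ has $L_2(I)$-entropy $\asymp\Theta(1/\varepsilon)$ as $\varepsilon\to0$. This use of duality comes from [BGL].

It suffices to treat the first class in Theorem 2, since for $b=1/T$ it is contained in the second. It contains
$$\mathcal P=\Big\{1+\kappa_0\Big(f-\int f\Big):f\in\mathcal A\Big\},\qquad\kappa_0=\min(1-b,B-1).$$
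Removing the mean changes the entropy bounds only by constant factors and a logarithmic term. So $\mathcal P$ also has entropy $H(\varepsilon)\asymp\Theta(1/\varepsilon)$.

For a large constant $A$ and small $\varepsilon$, we therefore have $H(A\varepsilon)\le H(2\varepsilon)/2$. By pigeonholing, $\mathcal P$ contains an $\varepsilon$-separated set of diameter at most $A\varepsilon$ with $e^{c\Theta(1/\varepsilon)}$ elements.

On $\mathcal P$ we have $\mathrm{KL}(p\|q)\lesssim\|p-q\|_2^2\asymp h^2(p,q)$. Apply Fano's inequality with $n\varepsilon^2$ equal to a small multiple of $\Theta(1/\varepsilon)$. This gives risk $\gtrsim n^{-2/3}(\log n)^{(2d-1)/3}$. ∎

## 7. Proof of Theorem 3

(a) Pavlides and Wellner perturb $f_0$ on one box. We superpose perturbations on boxes of all aspect ratios.

Choose a smooth $V$ supported in $(-1,1)$, equal to $1$ on $[-\frac12,\frac12]$, with $\int V=0$. The functions $V(2^j\cdot)$ are orthogonal, and at each point at most one of their derivatives is nonzero. For a fixed large $j_0$ and a small $\alpha>0$, put
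$$g(x)=\alpha2^{-\ell}\sum_{|k|=\ell,\ \min_i k_i\ge j_0}\ \prod_iV\big(2^{k_i}(x_i-x_{0,i})\big).$$
For large $\ell$ there are $\asymp\ell^{d-1}$ terms. Therefore
$$\int g=0,\qquad g(x_0)\asymp2^{-\ell}\ell^{d-1},\qquad\|g\|_2^2\asymp8^{-\ell}\ell^{d-1},\qquad|\partial_1\cdots\partial_dg|\le\alpha\|V'\|_\infty^d.$$
Integrating the last bound shows that every $\partial^Sg$ is bounded uniformly in $\ell$.

For small $\alpha$, the measure $\mu_0+(-1)^d\partial_1\cdots\partial_dg\,dx$ is nonnegative. Hence $f_n=f_0+g$ is an SMU density. The hypothesis on $\mu_0$ also bounds $f_0$ away from zero near $x_0$, so
$$h^2(f_n,f_0)\le\chi^2(f_n,f_0)\le C8^{-\ell}\ell^{d-1}.$$
Choose $2^\ell$ of order $(n\log^{d-1}n)^{1/3}$, large enough that this is at most $1/n$. Le Cam's two-point bound gives risk $\gtrsim g(x_0)\asymp s_n$.

(b) We use Smolyak's sparse tensor construction. Take $\rho>0$ so that $x_0+[0,\rho]^d$ lies in the neighbourhood. Put
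$$a_j=\rho^{-1}2^j1_{[0,\rho2^{-j}]},\qquad\varphi_0=a_0,\qquad\varphi_j=a_j-a_{j-1}\quad(j\ge1).$$
The products $\varphi_k(x)=\prod_i\varphi_{k_i}(x_i-x_{0,i})$ are orthogonal, with $\|\varphi_k\|_2^2\lesssim2^{|k|}$ and $\|\varphi_k\|_1\lesssim1$.

For $j\ge1$ we have $\int\varphi_j=0$. In $\int f\varphi_k$ we may therefore replace $f$ by its mixed difference, based at $x_0$, in the variables with $k_i\ge1$. This gives $|\int f\varphi_k|\lesssim2^{-|k|}$. By telescoping and continuity, $\sum_k\int f\varphi_k=f(x_0)$.

The estimator $T_n=P_n\sum_{|k|\le\ell}\varphi_k$ thus has bias $\lesssim2^{-\ell}\ell^{d-1}$ and variance $\lesssim2^\ell\ell^{d-1}/n$. With $\ell$ as in (a), its risk is $\lesssim s_n$. ∎
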